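# Simultaneous Nonvanishing for $\mathrm{GL}_n\times\mathrm{GL}_N$ $L$-functions with $N\le 2n+1$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fix $n\ge1$ and cusp forms $\sigma_1,\dots,\sigma_k$ on groups $\mathrm{GL}(N_i)/\mathbb Q$ with $N_i\le 2n+1$. We show that, once $\sigma_2,\dots,\sigma_k$ are twisted by suitable fixed Dirichlet characters, infinitely many cusp forms $\pi$ on $\mathrm{GL}(n)$ make all the values $L(1/2,\pi\times\sigma_i)$ non-zero. There is no bound on $k$. For $k=1$, this gives every cusp form on $\mathrm{GL}(N)$ a non-vanishing twist by $\mathrm{GL}(\lfloor N/2\rfloor)$. We bound a mollified mean square by its diagonal term. The other terms are carried by skew lattices, and a symmetry of the Fourier coefficients of $\sigma_i$ shows that they are small.

## 1. Introduction

Given cuspidal representations $\sigma_i$ of $\mathrm{GL}(N_i)$ and an integer $n$, one expects infinitely many cuspidal $\pi$ on $\mathrm{GL}(n)$, with central character of finite order, for which all the $L(1/2,\pi\times\sigma_i)$ are non-zero.

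Michel, Ramakrishnan and Yang [MRY] proved this for $n=3$ and $(N_1,N_2)=(1,2)$ by a relative trace formula. For general $n$, it is known for $n-1$ characters (Tsuzuki, see [JN, §1.1]), for degrees $(n-1,n-1)$ (Yang [Y]), and for degrees $(n+1,n-1)$ under temperedness and ramification hypotheses (Jana and Nunes [JN]). Jana and Nunes single out one cusp form of large degree $N$ as the hardest case, and note that $N=n+1$ was new for $n>2$.

More is known in low rank. For $n=1$, the cases $N=2,3,4$ are due to Rohrlich [Ro], Luo [Lu], and Radziwiłł and Yang [RY], and the pair $(3,1)$ to Li, Li and Lin [LLL]. The case $n=2$, $N=4$ was treated by Blomer, Li and Miller [BLM].

In all these results the total degree $\sum N_i$ is at most $2n+2$. Here each degree may be as large as $2n+1$ and the total degree is arbitrary. The price is a fixed Dirichlet twist of all the $\sigma_i$ but one.

Let us describe the argument. There are about $Q^{n+1}$ forms $\pi$ of conductor near $Q$, while $L(1/2,\pi\times\sigma)$ is a sum of about $Q^{N/2}$ terms. So one may hope for orthogonality when $N\le 2n+1$. We view a Dirichlet polynomial as a function on the mirabolic subgroup of $\mathrm{GL}(n+1)$. Its mean square over $\pi$ is bounded by its mean square over rational points with denominator near $Q$. These points are well distributed unless a certain lattice of rank $n+1$ is skew.

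The main step is to show that the cusp form $\sigma$ puts little mass on skew lattices. We count pairs consisting of a short row vector and a short column vector, and prove that the count is symmetric in the two. This replaces a length $X$ by $X^{N/(n+1)-1}$, so an induction closes when $N<2n+2$. We conclude that for most $\pi$, the mollified values $L(1/2,\pi\times\sigma\times\chi)$ have mean close to $1$ as $\chi$ runs over the characters of a fixed large modulus. A statement about most $\pi$ can be applied to many $\sigma$ at once.

Several devices are borrowed. A supercuspidal component removes the continuous spectrum, as in [MRY] and [JN]. The exchange of roots comes from [JPSS] and [GRS]; we use an $L^2$ form of it. Averaging root numbers over Dirichlet twists goes back to [Ro], [BR] and [Lu]. Proposition 3.2 is in the spirit of the asymptotic large sieve [CIS]. The mollifier is Selberg's, handled by Fourier inversion as in [GT].

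## 2. The Main Result

All cuspidal representations are unitary and over $\mathbb Q$, and $L$-functions are finite Euler products in the sense that the Archimedean factor is omitted.

**Theorem A.** *Let $n,k\ge1$. For $1\le i\le k$, let $\sigma_i$ be a cuspidal automorphic representation of $\mathrm{GL}_{N_i}(\mathbb A)$ with $N_i\le 2n+1$. Then there are Dirichlet characters $\chi_1=1,\chi_2,\dots,\chi_k$ such that*
$$\prod_{i=1}^k L(1/2,\pi\times\sigma_i\times\chi_i)\neq0$$
*for infinitely many cuspidal representations $\pi$ of $\mathrm{GL}_n(\mathbb A)$ with central character of finite order.*

**Corollary B.** *Let $\sigma$ be cuspidal on $\mathrm{GL}_N(\mathbb A)$, $N\ge2$. Then $L(1/2,\pi\times\sigma)\ne0$ for infinitely many cuspidal $\pi$ on $\mathrm{GL}_{\lfloor N/2\rfloor}(\mathbb A)$ with central character of finite order.*

Both follow from a quantitative statement. In §3 we attach to the $\sigma_i$ a finite set of primes $S$, families $\mathcal F(Q)$ of cuspidal $\pi$ of conductor $\asymp Q$, and harmonic weights $w(\pi)>0$.

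**Theorem C.** *Let $\ell\ge5$ be a prime outside $S$. Let $\mathcal E_i(Q)$ be the set of $\pi\in\mathcal F(Q)$ with $L(1/2,\pi\times\sigma_i\times\chi)=0$ for all even $\chi\ne1$ modulo $\ell$. Then*
$$\limsup_{Q\to\infty}\ \frac{\sum_{\pi\in\mathcal E_i(Q)}w(\pi)}{\sum_{\pi\in\mathcal F(Q)}w(\pi)}\ll\frac1\ell,$$
*with an implied constant independent of $\ell$.*

**Remark 2.1.** No temperedness, self-duality or ramification hypothesis is made. For $n=3$, Theorem A applies to any number of cusp forms of degree at most $7$. We do not fix the central character of $\pi$, and we cannot remove $\chi_2,\dots,\chi_k$. So the expectation stated in §1 remains open in general. Nor do we reach $N=2n+2$, which for $n=1$ is the theorem of [RY].

### 2.1. Notation Guide

#### 2.1.1. Groups

Put $G_m=\mathrm{GL}_m$, embedded in larger groups in the upper left corner. Let $U_m$ be the upper unipotent subgroup, $P_m$ the mirabolic subgroup, and $\delta_m$ the modulus character of the Borel subgroup. We write $\psi$ for the standard character of $\mathbb Q\backslash\mathbb A$ and for the generic character of $U_m$. Put $[H]=H(\mathbb Q)\backslash H(\mathbb A)$. The standard basis vectors $e_j$ are rows or columns according to context.

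Let $Z_+$ be the group of positive scalars in $G_n(\mathbb R)$. Write the elements of $P=P_{n+1}$ as
$$p=x(b)h=\begin{pmatrix}h&b\\&1\end{pmatrix},$$
with right Haar measure $db\,dh$. Let $P[X]$ be the part of $[P]$ where $|\det p|=1/X$. We identify each $P[X]$, with its measure, with $[P]/Z_+$.

#### 2.1.2. Lattices

The successive minima of a Euclidean lattice $\Lambda$ of rank $r$ satisfy
$$\lambda_1\cdots\lambda_r\asymp\operatorname{covol}\Lambda,\qquad \#\{y\in\Lambda:|y|\le T\}\asymp\prod_i(1+T/\lambda_i).\tag{2.1}$$
A non-zero vector of the dual lattice has length at least $1/\lambda_r$.

To $p\in P[X]$ we attach the lattice of covolume $X$
$$\Lambda_p=\{p_\infty^{-1}y:\ y\in\mathbb Q^{n+1},\ p_f^{-1}y\in\widehat{\mathbb Z}^{n+1}\},$$
and we write $\lambda_i(p)$ for its minima. The height $\|\cdot\|$ of an adelic vector is the product of the Euclidean norm at $\infty$ and the maximum norms at the primes.

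#### 2.1.3. Results Used

**(K)** Let $\sigma_v$ be an irreducible unitary generic representation of $G_N(\mathbb Q_v)$. Every element of $C_c^\infty(U_N\backslash P_N,\psi)$ is the restriction of a unique smooth Whittaker function of $\sigma_v$ ([BZ], [J]). At $v=\infty$, for fixed support, the resulting map is continuous by the closed graph theorem.

**(W)** Let $\pi_p$ be a generic representation of $G_m(\mathbb Q_p)$ of conductor $1$ or $p$. Write $L(s,\pi_p)=\det(1-tp^{-s})^{-1}$ with $t$ of size $m$; in the second case $t$ has an eigenvalue $0$. The new vector satisfies
$$W(p^\kappa)=\delta_m^{1/2}(p^\kappa)s_\kappa(t)W(1)$$
for dominant $\kappa\in\mathbb Z^m$, with $\kappa_m=0$ in the second case ([Shi], [Ma]). Here $s_\kappa$ is the Schur function.

**(L)** Rankin–Selberg $L$-functions have their usual continuation, poles, functional equation and polynomial growth ([JPSS], [C]), and do not vanish at $s=1$ ([Sha]). The local exponents of a cuspidal representation have real part less than $1/2$ in absolute value ([JS]).

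**(D)** Let $\mathbb E_\chi$ be the average over even $\chi\ne1$ modulo $\ell$, and let $\epsilon_\chi$ be the Gauss sum divided by $\sqrt\ell$. Deligne's bound for hyper-Kloosterman sums [D] gives $\mathbb E_\chi\,\epsilon_\chi^j\chi(m)\ll_j\ell^{-1/2}$ for $j\ge1$.

#### 2.1.4. Other Conventions

The prime $\ell$ is fixed, and $Q$ is large in terms of it. Implied constants may depend on $n$, the $\sigma_i$ and the fixed test functions. They depend on $\ell$ only where indicated, and throughout §§5–6. The letter $B$ denotes an exponent independent of $\ell$ and $Q$, which may change from line to line. We put
$$\delta=\frac1{16n},\qquad R=Q^\theta,$$
where $\theta>0$ is sufficiently small in terms of $n$.

## 3. Test Functions and the Two Sides of the Mean Square

### 3.1. Intrinsic Data

Let $S$ be a non-empty finite set of primes outside which every $\sigma_i$ is unramified. For $p\in S$, choose a unitary supercuspidal $\tau_p$ of $G_n(\mathbb Q_p)$ such that no unramified twist of $\tilde\tau_p$ lies in the cuspidal support of any $\sigma_{i,p}$. Then $L(s,\tau_p\times\sigma_{i,p})=1$. From now on $\sigma$ is one of the $\sigma_i$, of degree $N$ and with Satake matrices $\alpha_p$.

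Let $\mathcal H$ be the tensor product, over $p\notin S$, of the rings of symmetric Laurent polynomials in the eigenvalues of $t_p\in G_n(\mathbb C)$. We regard its elements as functions on $\prod_p\mathrm U(n)$. This gives a conjugation and an $L^2$-norm, for which the products $s_\kappa=\prod_ps_{\kappa_p}(t_p)$ are an orthonormal basis. Give $s_\kappa$ the degree $\prod_p p^{|\kappa_p|}\in\mathbb Q_{>0}$, where $|\kappa_p|$ is the sum of the entries. Write $F_m$ for the component of $F\in\mathcal H$ of degree $m$.

Define $a(m),a'(m)\in\mathcal H$ by
$$\sum_m\frac{a(m)}{m^s}=\prod_{p\notin S}\det(1-p^{-s}\alpha_p\otimes t_p)^{-1}=\Big(\sum_m\frac{a'(m)}{m^s}\Big)^{-1}.$$
By Cauchy's identity, $a(p^j)=\sum_\kappa s_\kappa(\alpha_p)s_\kappa(t_p)$, summed over the partitions of $j$.

A *block of length $X$* is an element
$$A=\sum_ma(m)\chi(m)v(m/X),\qquad \tfrac12\le X\le Q^{N/2+1/4},$$
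where $\chi$ is an even character modulo $\ell$ and $v$ is smooth with support in $[1,4]$. We write $\mathcal S(A)$ for a $C^B$-norm of $v$. The Rankin–Selberg bound gives $\|A\|^2\ll\mathcal S(A)^2X$.

### 3.2. Construction of the Test Function

- At $p\in S$, let $V_p\ne0$ be a Whittaker function of $\tilde\tau_p$ multiplied by the indicator function of $|\det|_p=1$. It is compactly supported modulo $U_n$ and lies in the Bernstein component of $\tilde\tau_p$.
- At $\infty$, let $V_\infty$ be a right $\mathrm O(n)$-invariant element of $C_c^\infty(Z_+U_n\backslash G_n(\mathbb R),\psi)$.
- At the other places, for $F=\sum c(\kappa)s_\kappa\in\mathcal H$, let $K_F$ be the spherical $(U_n,\psi)$-equivariant function whose value at $(p^{\kappa_p})_p$ is $\delta_n^{1/2}c(\kappa)$.

Put $V=V_\infty\prod_{p\in S}V_p$, and define a function on $[P]/Z_+$ by
$$\Theta_F(x(b)h)=\sum_{\gamma\in U_n(\mathbb Q)\backslash G_n(\mathbb Q)}\psi(e_n\gamma b)\,(VK_F)(\gamma h)=\sum_{u\in\mathbb Q^n}\theta_{F,u}(h)\psi(ub).$$
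The Whittaker coefficient of this mirabolic series is $VK_F$. Unfolding therefore gives
$$\int_{P[X]}|\Theta_F|^2=\|V\|^2\|F\|^2.\tag{3.1}$$

By (W), pairing $K_F$ with the normalized spherical Whittaker function of parameter $t$ gives $F(t)$. So multiplication in $\mathcal H$ corresponds to Hecke operators. In particular:

> **(H)** If $M$ is $a'(d)$ or its conjugate, then $\Theta_{FM}$ is a linear combination of right translates of $\Theta_F$ by elements $g\in G_n(\mathbb A_f)$ with $dg^{\pm1}$ integral. The absolute values of the coefficients add up to $O(d^B)$.

### 3.3. The Spectral Side

Let $q\in[Q,2Q]$ be prime. Define a function on $\mathbb Z_q^n$ by
$$\Xi(u)=\mathbf 1_{u\equiv e_n\ (q)}-\frac1{q-1}\sum_{c\in\mathbb F_q^\times}\mathbf 1_{u\equiv ce_n\ (q)}.$$
If $F$ is polynomial in $t_q$, put $\mathcal P_F(h)=\sum_u\theta_{F,u}(h)\Xi(uh_q)$. For cuspidal $\pi$ trivial on $Z_+$, with orthonormal basis $\mathfrak B_\pi$, put
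$$w_V(\pi)=(q^n-1)\sum_{\varphi\in\mathfrak B_\pi}\Big|\int_{[G_n]/Z_+}\mathcal P_1\,\varphi\Big|^2.$$
Let $\mathcal F_q$ be the set of $\pi$ with $w_V(\pi)>0$, and let $\mathcal F(Q)$ be the union of the $\mathcal F_q$.

A member of $\mathcal F_q$ is an unramified twist of $\tau_p$ at each $p\in S$. At $q$ it has conductor $q$, with ramified central character because $\Xi$ has mean zero under scaling. It is spherical at every other place. We evaluate $F(\pi)$ at the matrices $t_p$ of (W), so that $L(s,\pi\times\sigma)=\sum a(m)(\pi)m^{-s}$.

For two functions $\Theta,\Theta'$ on $[P]/Z_+$ with Fourier coefficients $\theta_u,\theta'_u$, and for any integer $q\ge1$, define
$$\mathcal B_q(\Theta,\Theta')=\int_{[G_n]/Z_+}\ \sum_{\substack{u,u'\\ (u-u')h_p\in q\mathbb Z_p^n\ \text{for all }p\mid q}}\theta_u(h)\overline{\theta'_{u'}(h)}\,dh.$$
This form is positive semi-definite.

**Lemma 3.1.** *For prime $q\in[Q,2Q]$ and $F$ polynomial in $t_q$, we have*
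$$\sum_{\pi\in\mathcal F_q}w_V(\pi)=\|V\|^2+O(q^{-1/2}),\qquad \sum_{\pi\in\mathcal F_q}w_V(\pi)|F(\pi)|^2\le4\,\mathcal B_q(\Theta_F,\Theta_F).$$

*Proof.* For $u_0\in\mathbb F_q^n$, let $\mathcal P_F^{u_0}$ be the sum of the $\theta_{F,u}(h)$ with $uh_q\equiv u_0$. Right translation by $G_n(\mathbb Z_q)$ shows that these functions have the same norm for all $u_0\ne0$. Hence
$$(q^n-1)\|\mathcal P_F\|^2\le4\sum_{u_0}\|\mathcal P_F^{u_0}\|^2=4\,\mathcal B_q(\Theta_F,\Theta_F).$$
Unfolding and (W) give $\int\mathcal P_F\varphi=F(\pi)\int\mathcal P_1\varphi$. Indeed, at $q$ the factor $\Xi$ removes the $\kappa$ with $\kappa_n>0$, for which $s_\kappa(t_q)=0$, and on the others it projects to the new vector. Bessel's inequality now gives the second claim.

The function $\mathcal P_1$ is cuspidal by the choice of $V_p$, so the first sum equals $(q^n-1)\|\mathcal P_1\|^2$. For $F=1$ we may take $h$ in a fixed compact set with $h_f\in G_n(\widehat{\mathbb Z})$. Then $u$ lies in a fixed finite set, whose elements are distinct and non-zero modulo $q$. By (3.1), $(q^n-1)\|\mathcal P_1^{e_n}\|^2=\|V\|^2$. At each $h$ only $O(1)$ of the $\mathcal P_1^{ce_n}(h)$ are non-zero, so their average over $c$ has norm $O(q^{-1/2}\|\mathcal P_1^{e_n}\|)$. ∎

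Write $L(s,\pi_\infty)=\prod_j\Gamma_{\mathbb R}(s+r_j)$ and $L(s,\sigma_\infty)=\prod_i\Gamma_{\mathbb R}(s+\nu_i)$. Put
$$c_\pi=2+\max_j|r_j|,\qquad \Delta_{\sigma,\pi}(z)=\prod_{i,j}\big(\tfrac12-z+\bar\nu_i-r_j\big).$$
For each symmetric polynomial $D(r)$, there is an element $D$ of the center of the enveloping algebra such that $w_{DV}(\pi)=|D(r)|^2w_V(\pi)$. This has two uses.

First, $c_\pi^Bw_V(\pi)$ is bounded by a finite sum of weights $w_{DV}(\pi)$. So upper bounds valid for every $V$ remain valid with a factor $c_\pi^B$ inserted.

Second, take $D(r)=\prod_i\Delta_{\sigma_i,\pi}(0)$, which is non-zero at $r=0$ by (L). Choose $V_\infty$ to pair non-trivially with the spherical Whittaker function of parameter $0$. Then $DV\ne0$. **The weights and the family in Theorem C are those of $DV$.** By Lemma 3.1 their total mass is $\asymp Q/\log Q$.

### 3.4. The Geometric Side

The terms $u=u'$ of $\mathcal B_q$ give (3.1). In §§4–6 we show that the remaining terms are small on average over $q$, with the following result.

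**Proposition 3.2.** *Let $F$ be a sum of at most $R^2$ terms $X^{-1/2}AM$. In each term, $A$ is a block of some length $X$ with $\mathcal S(A)\le\mathcal S$, and $M$ is $a'(d)$ or its conjugate for some $d\le R$. Then for $q_0$ prime to $\ell$,*
$$\sum_{\substack{q\in[Q,2Q]\ \mathrm{prime}\\ q\equiv q_0\ (\ell)}}\ \sum_{\pi\in\mathcal F_q}w_V(\pi)|F(\pi)|^2\ll\frac{Q}{\ell\log Q}\|F\|^2+O_\ell(\mathcal S^2Q^{1-\delta/4}).$$

## 4. A Symmetry of the Fourier Coefficients

In this section $G=G_N$, with center $Z$, and $\phi$ is a smooth cusp form in $\sigma$. Put $\tilde\phi(g)=\phi({}^tg^{-1})$. For $g\in G(\mathbb A)$ and a column $y\in\mathbb P^{N-1}(\mathbb Q)$, define
$$H(g)=\|e_Ng\|^N|\det g|^{-1},\qquad H^*(g,y)=\|g^{-1}y\|^N|\det g|.$$
Let $U^{(j)}$ be the unipotent radical of the standard parabolic of type $(j,1,\dots,1)$. Put
$$\phi_j(g)=\int_{[U^{(j)}]}\phi(ug)\overline\psi(u)\,du,\qquad \Omega_j=Z(\mathbb A)P_j(\mathbb Q)U^{(j)}(\mathbb A)\backslash G(\mathbb A).$$
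With $\mathbb P^{j-1}$ spanned by $e_1,\dots,e_j$, we study
$$T_j(\phi;X,Y)=\int_{\Omega_j}|\phi_j(g)|^2\,\mathbf 1_{H(g)\le X}\ \#\{y\in\mathbb P^{j-1}(\mathbb Q):H^*(g,y)\le Y\}\,dg.$$

### 4.1. The Symmetry

**Proposition 4.1.** *We have $T_1\le\dots\le T_N$ and $T_j(\phi;X,Y)=T_j(\tilde\phi;Y,X)$.*

*Proof.* Expand $\phi_j$ along the last column of $P_j$. The constant term vanishes by cuspidality. The other coefficients are the $\phi_{j-1}(\gamma g)$ with $\gamma\in P_{j-1}(\mathbb Q)\backslash G_{j-1}(\mathbb Q)$. So Parseval's identity gives
$$\int_{\Omega_j}|\phi_j|^2f=\int_{\Omega_{j-1}}|\phi_{j-1}|^2f\tag{4.1}$$
for every $f\ge0$ that is left invariant under $Z(\mathbb A)G_{j-1}(\mathbb Q)U^{(j-1)}(\mathbb A)$.

By (4.1), the points with $y_j=0$ contribute $T_{j-1}$ to $T_j$, where $T_0=0$. The other points form the $P_j(\mathbb Q)$-orbit of $e_j$, whose stabilizer is $G_{j-1}(\mathbb Q)$. Hence
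$$T_j-T_{j-1}=\int_{Z(\mathbb A)G_{j-1}(\mathbb Q)U^{(j)}(\mathbb A)\backslash G(\mathbb A)}|\phi_j(g)|^2\,\mathbf 1_{H(g)\le X}\,\mathbf 1_{H^*(g,e_j)\le Y}\,dg.\tag{4.2}$$
It suffices to show that (4.2) is symmetric.

For $j\le i\le N$, let $L_i$ be the unipotent group with free entries in the positions
$$(b,b')\ \ (j\le b<b'),\qquad (a,b)\ \ (a<j,\ b>i),\qquad (b,a)\ \ (a<j\le b<i).$$
Give it the character $\psi(u_{j,j+1}+\dots+u_{N-1,N})$, and let $\phi_{L_i}$ be the corresponding Fourier coefficient. Then $L_j=U^{(j)}$. Let $I_i$ be the integral (4.2) with $(U^{(j)},\phi_j)$ replaced by $(L_i,\phi_{L_i})$. We claim that $I_i=I_{i+1}$.

Let $\mathsf X$ and $\mathsf Y$ be the groups with entries in the positions $(a,i+1)$ and $(i,a)$ respectively, for $a<j$. Let $C=L_i\cap L_{i+1}$. Then $L_i=C\mathsf X$ and $L_{i+1}=C\mathsf Y$. The unipotent group $C\mathsf X\mathsf Y$ normalizes $C$ and its character, and is normalized by $G_{j-1}$. It fixes the row $e_N$ and the column $e_j$, so it preserves both heights in (4.2).

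The commutator of $\mathsf Y$ and $\mathsf X$ lies in the position $(i,i+1)$, and it identifies $\mathsf Y(\mathbb Q)$ with the dual of $[\mathsf X]$. The Fourier coefficients of $x\mapsto\phi_C(xg)$ on $[\mathsf X]$ are therefore the numbers $\phi_{L_i}(\eta g)$, $\eta\in\mathsf Y(\mathbb Q)$. The same holds with $\mathsf X$ and $\mathsf Y$ interchanged. Two applications of Parseval's identity give
$$\int_{\mathsf Y(\mathbb A)}|\phi_{L_i}(yg)|^2dy=\int_{[\mathsf X]}\int_{[\mathsf Y]}|\phi_C(xyg)|^2dy\,dx=\int_{\mathsf X(\mathbb A)}|\phi_{L_{i+1}}(xg)|^2dx.$$
Multiply by the two indicator functions and integrate over $Z(\mathbb A)G_{j-1}(\mathbb Q)(C\mathsf X\mathsf Y)(\mathbb A)\backslash G(\mathbb A)$. This proves the claim, so (4.2) equals $I_N$.

Finally, define $w$ by $we_a=e_a$ for $a<j$ and $we_b=(-1)^be_{N+j-b}$ for $b\ge j$. The map $u\mapsto w\,{}^tu^{-1}w^{-1}$ carries $L_j$ to $L_N$ and respects the characters. Hence $\tilde\phi_j(g)=\phi_{L_N}(w\,{}^tg^{-1})$. The substitution $g\mapsto w\,{}^tg^{-1}$ interchanges $H(g)$ and $H^*(g,e_j)$. Thus $I_N$ is the integral (4.2) for $(\tilde\phi;Y,X)$. ∎

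### 4.2. The Induction on the Length

Suppose that $n+2\le N\le2n+1$, and put $\alpha=(n+1)/N\in(\frac12,1)$. On $\Omega_{n+1}$, put
$$d\mu_\phi=|\phi_{n+1}|^2dg,\qquad Y_1(g)=\min_{y\in\mathbb P^n(\mathbb Q)}H^*(g,y).$$

**Proposition 4.2.** *For $X\ge1$, $Y>0$ and $\varepsilon>0$,*
$$\mu_\phi\{H\le X,\ Y_1\le Y\}\ll_\varepsilon(XY)^\alpha X^\varepsilon.$$
*The implied constant is bounded by the square of a continuous seminorm of $\phi$.*

*Proof.* Put
$$I(X)=X^{-\alpha}\int_{H\le X}Y_1^{-\alpha}\,d\mu_\phi,$$
and define $\tilde I$ in the same way from $\tilde\phi$. It suffices to show that $I(X)\ll X^\varepsilon$.

The heights $\|g^{-1}y\|$, $y\in\mathbb P^{j-1}(\mathbb Q)$, are the lengths of the primitive vectors of a lattice of rank $j$. By (2.1), the count in $T_j$ is $\ll(Y/\min_yH^*(g,y))^{j/N}$. For $j=n+1$ this gives
$$T_{n+1}(\phi;X,Y)\ll(XY)^\alpha I(X).\tag{4.3}$$

For $j=N$, the function $|\phi(g)|^2/\min_yH^*(g,y)$ is bounded, by rapid decay. The Iwasawa decomposition shows that $\{H\le X\}\subset\Omega_N$ has volume proportional to $X$. Hence $T_{n+1}\le T_N\ll XY$. In the same way, (4.1) gives $\mu_\phi\{H\le X\}\ll X$. A dyadic decomposition of the range $Y_1\le1$ now yields
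$$I(X),\ \tilde I(X)\ll X^{1-\alpha}\qquad(X>0).\tag{4.4}$$

By Proposition 4.1, and (4.3) for $\tilde\phi$,
$$\mu_\phi\{H\le X,\ Y_1\le Y\}\le T_{n+1}(\tilde\phi;Y,X)\ll(XY)^\alpha\tilde I(Y).$$
Put $\beta=1/\alpha-1<1$. The region $Y_1>X^\beta$ contributes $\ll X^{1-\alpha-\alpha\beta}=1$ to $I(X)$. Decomposing the rest dyadically, we obtain
$$I(X)\ll1+\sum_{j\ge0}\tilde I(2^{-j}X^\beta),$$
and the same holds with $I$ and $\tilde I$ interchanged. By (4.4), the terms with argument below $1$ contribute $O(1)$. So the function $J(X)=\sup_{[1,X]}(I+\tilde I)$ is finite and satisfies
$$J(X)\ll1+J(X^\beta)\log 2X.$$
Since $\beta<1$, this implies $J(X)\ll_\varepsilon X^\varepsilon$. The form $\phi$ enters the constants only through the weighted supremum norms used for (4.4). ∎

## 5. The Contribution of Skew Lattices

For $p\in P[X]$, put
$$E(p)=\frac{X}{Q^{n+1}}\sum_{y\in\Lambda_p}\Big(1+\frac{|y|}Q\Big)^{-n-2}.$$
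By (2.1),
$$E(p)\asymp\frac X{Q^{n+1}}\prod_{i=1}^{n+1}\Big(1+\frac Q{\lambda_i(p)}\Big)\asymp\prod_{i=1}^{n+1}\Big(1+\frac{\lambda_i(p)}Q\Big).\tag{5.1}$$

**Proposition 5.1.** *Let $A$ be a block of length $X$ with $\mathcal S(A)\le1$. Then*
$$\int_{\substack{P[X]\\ \lambda_{n+1}>Q^{1-\delta}}}|\Theta_A|^2E\ll XQ^{-\delta},\qquad \int_{P[X]}|\Theta_A|^2E\ll X.$$

*Proof.* The second bound follows from the first, (3.1) and (5.1).

On $P[X]$, a term $\gamma$ of degree $m$ in $\Theta_A$ has $|\det\gamma h|_\infty=m/X$. Viewing $\chi$ as an idele class character, we also have $\chi(m)=\chi(\det h)\chi_\ell(\det\gamma h)^{-1}$. Hence on $P[X]$,
$$\Theta_A(p)=\chi(\det p)\sum_{\gamma\in U_{n+1}(\mathbb Q)\backslash P(\mathbb Q)}\mathcal K(\gamma p),$$
where $\mathcal K$ is a $(U_{n+1},\psi)$-equivariant product of local functions.

At $\infty$, at $\ell$ and on $S$, these functions are compactly supported modulo $U_{n+1}$. The one at $\infty$ is $V_\infty(h)v(|\det h|)$. At any other prime $p$, the function is spherical, with value $\delta_n^{1/2}(p^\kappa)s_\kappa(\alpha_p)$ at $p^\kappa$ when $\kappa$ is a partition, and zero otherwise.

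*Suppose that $N\ge n+2$.* On $G_n$ we have $\delta_N=\delta_n|\det|^{N-n}$. Extend the compactly supported local functions to $P_N$. By (K) and (W), there is $\phi$ in a bounded subset of $\sigma$ whose Whittaker function restricts on $P$ to $|\det|^{(N-n)/2}\mathcal K$. Thus
$$|\Theta_A|^2=X^{N-n}|\phi_{n+1}|^2\quad\text{on }P[X].$$
On $P[X]$ we also have $H(p)=X$ and $Y_1(p)=\lambda_1(p)^N/X$.

The Sobolev inequality gives
$$|\phi_{n+1}(p)|^2\ll\sum_D\int_{\mathcal N}|(D\phi)_{n+1}(pg)|^2dg.$$
Here $D$ runs over finitely many differential operators, and $\mathcal N$ is a fixed compact neighborhood of $1$ in $G_N(\mathbb A)$.

Use Iwasawa coordinates $ptk$ on $\Omega_{n+1}$, with $t=\operatorname{diag}(I_n,t_{n+1},\dots,t_{N-1},1)$. The measure is $|\det p|^{n-N}db\,dh\,dt\,dk$ times a positive character of $t$. Writing $g\in\mathcal N$ in the same coordinates shows that
$$X^{N-n}\int_{P[X]}\int_{\mathcal N}f(pg)\,dg\,dp\ll\int_{\Omega_{n+1}}f\qquad(f\ge0).$$
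Right translation by $\mathcal N$ changes heights by bounded factors. So Proposition 4.2, with $Y\asymp c^N/X$, gives
$$\int_{P[X],\ \lambda_1\le c}|\Theta_A|^2\ll c^{n+1}Q^\varepsilon\qquad(c>0).\tag{5.2}$$

Now let $\lambda_{n+1}>Q^{1-\delta}$. Since $X\le Q^{n+3/4}$, we have
$$\lambda_1\ll(XQ^{\delta-1})^{1/n}\le Q^{1-3\delta}.$$
Then (5.1) gives $E\ll XQ^{\delta-1}\lambda_1^{-n}$. Summing (5.2) over dyadic $c\ll Q^{1-3\delta}$ bounds the integral by $XQ^{-2\delta+\varepsilon}$.

*Suppose that $N\le n+1$.* Group the terms of $\Theta_A$ by cosets of $P_N(\mathbb Q)U_{n+1}(\mathbb Q)$. Each group has the form
$$\sum_{\gamma\in U_N(\mathbb Q)\backslash P_N(\mathbb Q)}\mathcal K(\gamma g),\qquad g\in P(\mathbb Q)p.\tag{5.3}$$
Modulo $U_{n+1}(\mathbb Q)$, the part of the support of $\mathcal K$ with $|\det|=1/X$ consists of matrices of height $Q^{O(1)}$. So there are $Q^{O(1)}$ non-zero groups, and $E\ll Q^{O(1)}$ on the support.

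Write $g=up'tk$. Here $u$ lies in the unipotent radical of type $(N,1,\dots,1)$, $p'\in P_N(\mathbb A)$, $k$ lies in the maximal compact subgroup of $G_n(\mathbb A)$, and
$$t=\operatorname{diag}(t_NI_N,t_{N+1},\dots,t_{n+1}),\qquad t_{n+1}=1.$$
If (5.3) is non-zero, then $t$ lies in a fixed compact set at $\infty$, at $\ell$ and on $S$. At the other primes, $t_i$ is a unit for $i>N$, because $s_\kappa(\alpha_p)=0$ when $\kappa$ has more than $N$ parts.

By (K) and (W), the sum (5.3) is $O(Q^{O(1)})\phi(p')$, with $\phi$ in a bounded subset of $\sigma$. The first $N$ coordinates cut out a sublattice $\Lambda'\subset\Lambda_g=\Lambda_p$, which is similar to the lattice of $p'$. It has covolume $\asymp X$, and the quotient has bounded minima.

So $\lambda_{n+1}(p)>Q^{1-\delta}$ forces $\lambda_N(\Lambda')\gg Q^{1-\delta}$, whereas $X^{1/N}\le Q^{3/4}$. For $N=1$ this is impossible. For $N>1$, rapid decay makes $\phi(p')$ smaller than any fixed negative power of $Q$. ∎

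## 6. The Off-Diagonal Terms

We now prove Proposition 3.2.

### 6.1. Reduction to Two Blocks

Fix a smooth $W\ge\mathbf 1_{[1,2]}$ supported in $[\frac12,3]$. Let $\rho_e$ be Selberg's sieve weights on the integers $e\le R$ prime to $\ell$, so that $\rho_1=1$ and $|\rho_e|\le1$. Put
$$\omega(q)=W(q/Q)\,\mathbf 1_{q\equiv q_0\,(\ell)}\Big(\sum_{e\mid q}\rho_e\Big)^2.$$
Then $\omega(q)\ge1$ at the primes of Proposition 3.2, and
$$|\omega|:=\sum_q\omega(q)\ll\frac{Q}{\ell\log Q},$$
with a constant independent of $\ell$.

By Lemma 3.1 and positivity, it suffices to bound $\sum_q\omega(q)\mathcal B_q(\Theta_F,\Theta_F)$. In view of (H), (3.1) and the smallness of $\theta$, the following lemma completes the proof.

**Lemma 6.1.** *For $i=1,2$, let $A_i$ be a block of length $X_i$ with $\mathcal S(A_i)\le1$. Let $\Theta_i$ be a translate of $\Theta_{A_i}$ as in* (H), *with $d\le R$. Then*
$$\sum_q\omega(q)\mathcal B_q(\Theta_1,\Theta_2)=|\omega|\int_{[P]/Z_+}\Theta_1\overline{\Theta_2}+O\big(R^BQ^{1-\delta/2}\sqrt{X_1X_2}\big).$$

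### 6.2. Proof of the Lemma

We may assume that $X_1\ge X_2$. Let $\mathcal D\subset P[X_1]$ be the set where $\lambda_{n+1}>Q^{1-\delta/2}$. A translation in (H), followed by the rescaling that restores $|\det|$, preserves the measure and changes each minimum by a factor of at most $R^B$. So Proposition 5.1 gives
$$\int_{\mathcal D}|\Theta_1|^2E\ll R^BX_1Q^{-\delta},\qquad \int_{P[X_2]}|\Theta_2|^2E\ll R^BX_2.\tag{6.1}$$

Represent the points of $P[X_1]$ as $x(b)h$ with $h_f\in G_n(\widehat{\mathbb Z})$. By the support of $V$, there are an integer $d\ll R^B$ and a number $1\le T\ll R^B$ such that all frequencies $u$ of $\Theta_i$ satisfy
$$u\in d^{-1}\mathbb Z^n,\qquad |uh_\infty|\le T(X_i/X_1)^{1/n}.\tag{6.2}$$
We may therefore take $b\in\mathbb R^n/d\mathbb Z^n$. Let $d_q$ be the largest divisor of $d$ prime to $q$. The congruence in $\mathcal B_q$ becomes $u-u'\in(q/d_q)\mathbb Z^n$.

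Fix $f\in C_c^\infty(\mathbb R^n)$ equal to $1$ on the ball of radius $2$, and write $e(t)=e^{2\pi it}$. Orthogonality in $b$ gives
$$\sum_q\omega(q)\mathcal B_q(\Theta_1,\Theta_2)=\int_{P[X_1]}\Theta_1\overline{\Theta_2}\,J,$$
where
$$J=\sum_q\omega(q)\sum_{v\in\mathbb Z^n}f\Big(\frac{qvh_\infty}{d_qT}\Big)e\Big(-\frac{qvb}{d_q}\Big).$$

**Outside $\mathcal D$.** The term $v=0$ is $|\omega|$. Any other contributing $v$ has $|vh_\infty|\ll R^B/Q$, and there are $Q^{O(1)}$ of them.

Open the square in $\omega$, and split $q$ into classes modulo a common multiple $m\ll R^B$ of $d$, $\ell$ and the two sieve variables. On each class $d_q$ is constant. By Poisson summation in $q$, the sum over the class is negligible unless $v'=(m/d_q)v$ satisfies $|v'b-j|\le R^B/Q$ for some $j\in\mathbb Z$.

In that case $(v'h_\infty,\,v'b-j)$ is a non-zero vector of length $\ll R^B/Q$ in the dual of $\Lambda_p$. This contradicts $\lambda_{n+1}\le Q^{1-\delta/2}$. Hence $J=|\omega|+O(Q^{-10})$ outside $\mathcal D$.

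**On $\mathcal D$.** Let $h_X$ be the positive multiple of $h_\infty$ with $|\det h_X|=1/X$. Put
$$k_X(b)=X(1+|h_X^{-1}b|)^{-n-2},\qquad J_X(b)=Q^{-n}\sum_{Q/2\le q\le3Q}\ \sum_{y\in\mathbb Z^n}k_X(b-y/q).$$
The vectors $(h_X^{-1}(y-qb),q)$ lie in the lattice of the corresponding point of $P[X]$. So $J_X\ll QE$ on $P[X]$. Poisson summation in $v$ gives $|J|\ll R^BJ_{X_1}$.

By (6.2), $\Theta_2$ is reproduced by convolution in $b$ with a kernel that is $\ll R^Bk_{X_2}$. Therefore $|\Theta_2|^2\ll R^B\,|\Theta_2|^2*k_{X_2}$. Since $X_1\ge X_2$, we have $k_{X_1}*k_{X_2}\ll k_{X_2}$. With (6.1), this gives
$$\int|\Theta_2|^2J_{X_1}\ll R^B\int|\Theta_2|^2J_{X_2}\ll R^BQX_2.$$
Now use Cauchy–Schwarz, the first bound in (6.1), and $E\gg1$:
$$\int_{\mathcal D}|\Theta_1\Theta_2|\,(|J|+|\omega|)\ll R^B(Q^{1-\delta}X_1)^{1/2}(QX_2)^{1/2}.$$
This proves Lemma 6.1, and with it Proposition 3.2. ∎

## 7. The Diagonal Term

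Put $\eta=1/\log Q$. Fix $g,g_0\in C_c^\infty(\mathbb R)$ such that:

- $g=1$ on $[0,\frac N2+\frac18]$, and $g=0$ beyond $\frac N2+\frac14$;
- $g_0(0)=1$, and $g_0=0$ beyond $\theta$.

For $\xi\in\mathbb R$, define
$$A_{\xi,\chi}=\sum_m\frac{a(m)\chi(m)}{m^{1/2+\eta(1+i\xi)}}\,g(\eta\log m),\qquad M_\chi=\sum_d\frac{a'(d)\chi(d)}{d^{1/2}}\,g_0(\eta\log d).$$
For $c$ prime to $\ell$, put
$$F_\xi=\mathbb E_\chi A_{\xi,\chi}M_\chi-1,\qquad F^*_{\xi,c}=\mathbb E_\chi\,\overline{\epsilon_\chi^{nN}\chi(c)}\ A_{\xi,\chi}\overline{M_\chi}.$$
After a smooth dyadic partition in $m$, both have the form required in Proposition 3.2, with $\mathcal S\ll(1+|\xi|)^B$.

**Proposition 7.1.** *We have $\|F_\xi\|^2+\|F^*_{\xi,c}\|^2\ll(1+|\xi|)^B/\ell$.*

*Proof.* Let $A$ and $M$ be the above sums for the principal character modulo $\ell$. Twisting by $\chi$ multiplies the component of degree $m$ by $\chi(m)$, and components of different degrees are orthogonal. So (D) gives
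$$\|F^*_{\xi,c}\|^2\ll\ell^{-1}\|A\overline M\|^2=\ell^{-1}\|AM\|^2.$$
Similarly, $\mathbb E_\chi\chi(m)\ll1/\ell$ unless $m\equiv\pm1\ (\ell)$. It therefore suffices to prove
$$\|AM\|^2\ll(1+|\xi|)^B,\qquad \sum_{\substack{m>1\\ m\equiv\pm1\,(\ell)}}\|(AM)_m\|^2\ll\frac{(1+|\xi|)^B}{\ell}.\tag{7.1}$$

Let $\mathcal L(s)=\sum_{\ell\nmid m}a(m)m^{-s}$. Apply Fourier inversion to $g(t)$ and $e^tg_0(t)$. This writes $AM$, degree by degree, as the integral of
$$\mathcal R=\frac{\mathcal L(\frac12+\eta(1+i\xi_1))}{\mathcal L(\frac12+\eta(1+i\xi_2))}$$
against a fixed Schwartz function of $(\xi_1-\xi,\xi_2)$. By Minkowski's inequality, it is enough to prove (7.1) for $\mathcal R$, with $T=|\xi_1-\xi_2|$ in place of $|\xi|$.

Below, $p$ runs over the primes outside $S\cup\{\ell\}$. We have
$$\mathcal R=\exp\sum_{p,j}\frac{z(p^j)\operatorname{Tr}t_p^j}{j},\qquad |z(p^j)|^2\le\frac{|\operatorname{Tr}\alpha_p^j|^2}{p^{j(1+2\eta)}}\min(2,T\eta\log p^j)^2.$$
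By Cauchy's identity, the factor at $p$ is $\sum_\kappa s_\kappa[z]s_\kappa(t_p)$. Here $s_\kappa[z]$ is the Schur function with its power sums specialized to the $z(p^j)$. Dropping the condition that $\kappa$ has at most $n$ parts, and using Cauchy's identity again, we get
$$\|\mathcal R_m\|^2\le\varrho(m),\qquad\text{where}\quad\sum_m\frac{\varrho(m)}{m^s}=\exp\sum_{p,j}\frac{|z(p^j)|^2}{jp^{js}}.$$

For $\chi\ne1$ modulo $\ell$, the twist $\sigma\otimes\chi$ is ramified at $\ell$, so it is not isomorphic to $\sigma$. By (L), $L(s,\sigma\times\tilde\sigma\times\chi)$ is then regular and non-zero at $s=1$. For $\chi=1$ it has a simple pole. Taking logarithmic derivatives, we find
$$\sum_{p,j}\frac{|\operatorname{Tr}\alpha_p^j|^2\log p}{p^{j(1+y)}}\ll\frac1y\quad(y>0),\qquad \sum_{p^j\equiv b\,(\ell)}\frac{|\operatorname{Tr}\alpha_p^j|^2\log p}{p^{j(1+2\eta)}}\ll\frac1{\ell\eta}.$$
The first bound and $\min(2,x)^2\ll1-e^{-x}$ give
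$$\sum_{p,j}\frac{|z(p^j)|^2}j\ll\int_0^{T\eta}\frac{dy}{2\eta+y}\le\log(1+T).$$
Hence $\sum_m\varrho(m)\le(1+T)^B$, which is the first half of (7.1).

The second bound and $\min(2,x)^2\le2x$ give $\sum_{p^j\equiv b}|z(p^j)|^2/j\ll T/\ell$ for every class $b$. For $m>1$, differentiating the generating series yields
$$\varrho(m)=\sum_{p^j\mid m}\frac{\log p}{\log m}|z(p^j)|^2\varrho(m/p^j)\le\sum_{p^j\mid m}\frac{|z(p^j)|^2}j\,\varrho(m/p^j).$$
Summing over $m>1$ with $m\equiv\pm1\ (\ell)$ gives $\ll(T/\ell)\sum_m\varrho(m)$. This is the second half of (7.1). ∎

## 8. Conclusion of the Proof of the Main Theorems

Let $\pi\in\mathcal F_q$, and let $\chi\ne1$ be even modulo $\ell$. Put $L(s,\chi)=L(s,\pi\times\sigma\times\chi)$. This function is entire, because $\pi$ is ramified at $q$ and $\sigma$ is not.

Its conductor is $C=C_0q^N\ell^{nN}$, where $C_0$ depends only on $\sigma$ and the $\tau_p$. Its root number is
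$$\epsilon_\pi\,\epsilon_\chi^{nN}\chi(c),\qquad c=C_0q^N,$$
where $|\epsilon_\pi|=1$ and $\epsilon_\pi$ is independent of $\chi$.

Write $\Delta=\Delta_{\sigma,\pi}$, and put
$$\Delta^*(z)=\Delta(-z)\prod_{i,j}\frac{\Gamma_{\mathbb R}(\frac12+z+\bar\nu_i-r_j)}{\Gamma_{\mathbb R}(\frac12-z+\nu_i+r_j)}.$$
By (L), the factor $\Delta(-z)$ cancels every pole with $\operatorname{Re}z\ge0$. Since $\{-r_j\}=\{\bar r_j\}$, Stirling's formula bounds $\Delta^*$ polynomially in $c_\pi$ and $|z|$ on vertical strips in that half-plane.

Fix an even $f\in C_c^\infty((-\frac1{16},\frac1{16}))$ with integral $1$, and put $k(z)=\int f(t)Q^{zt}dt$. The residue theorem and the functional equation give
$$\Delta(0)L(\tfrac12,\chi)=\frac1{2\pi i}\int_{(3)}\Big\{\Delta(z)L(\tfrac12+z,\chi)+\epsilon_\pi\epsilon_\chi^{nN}\chi(c)\Delta^*(z)\overline{L(\tfrac12+\bar z,\chi)}\Big\}k(z)C^{z/2}\frac{dz}z.$$

Insert the factor $g(\eta\log m)$ in both Dirichlet series. The discarded terms have $m>Q^{N/2+1/8}$. Moving the contour far to the right shows that they contribute $O_\ell(c_\pi^BQ^{-10})$. For the remaining finite sums, move the contour to $z=\eta(1+i\xi)$. We obtain
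$$\Delta(0)L(\tfrac12,\chi)=\int\kappa_\pi(\xi)A_{\xi,\chi}(\pi)\,d\xi+\epsilon_\chi^{nN}\chi(c)\int\kappa_\pi^*(\xi)\overline{A_{\xi,\chi}(\pi)}\,d\xi+O_\ell(c_\pi^BQ^{-10}).\tag{8.1}$$
The kernels $\kappa_\pi,\kappa^*_\pi$ do not depend on $\chi$. As $C^\eta\ll1$, both are $\ll c_\pi^B\Psi(\xi)$ for a fixed rapidly decreasing function $\Psi$. Moreover,
$$\int\kappa_\pi(\xi)\,d\xi=\frac1{2\pi i}\int_{(\eta)}\Delta(z)k(z)C^{z/2}\frac{dz}z=\Delta(0),$$
as one sees by moving the contour to the left, using $C^{1/2}>Q^{1/16}$.

*Proof of Theorem C.* Let $\sigma=\sigma_i$ and $\pi\in\mathcal E_i(Q)$, so that the left side of (8.1) vanishes for every $\chi$. Multiply by $M_\chi(\pi)$, which is $O(Q)$, and apply $\mathbb E_\chi$. This gives
$$-\Delta(0)=\int\kappa_\pi(\xi)F_\xi(\pi)\,d\xi+\int\kappa_\pi^*(\xi)\overline{F^*_{\xi,c}(\pi)}\,d\xi+O_\ell(c_\pi^BQ^{-9}).$$
By construction, $w(\pi)\ll c_\pi^B|\Delta(0)|^2w_V(\pi)$. So Cauchy–Schwarz gives
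$$w(\pi)\ll c_\pi^Bw_V(\pi)\Big(\int\Psi(\xi)\big(|F_\xi(\pi)|^2+|F^*_{\xi,c}(\pi)|^2\big)d\xi+Q^{-1}\Big).$$
The class of $c$ modulo $\ell$ depends only on the class of $q$. We sum over $\pi$ and over each of the $\ell-1$ classes of $q$, absorbing $c_\pi^B$ as in §3.3. Lemma 3.1 and Propositions 3.2 and 7.1 yield
$$\sum_{\pi\in\mathcal E_i(Q)}w(\pi)\ll\frac{Q}{\ell\log Q}+O_\ell(Q^{1-\delta/4}).$$
The total mass of $\mathcal F(Q)$ is $\asymp Q/\log Q$, and the theorem follows. ∎

*Proof of Theorem A and Corollary B.* Fix $\ell$ so large that the bound in Theorem C is less than $1/(2k)$ for each $i$. For all large $Q$, at least half of the mass of $\mathcal F(Q)$ then lies outside $\bigcup_i\mathcal E_i(Q)$. Each such $\pi$ has a tuple $(\chi_1',\dots,\chi_k')$ of characters modulo $\ell$ with
$$L(1/2,\pi\times\sigma_i\times\chi_i')\ne0\qquad\text{for all }i.$$
The conductors of these $\pi$ tend to infinity with $Q$, and there are only finitely many tuples. So one tuple serves infinitely many $\pi$. Replace $\pi$ by $\pi\otimes\chi_1'$ and put $\chi_i=\chi_i'\overline{\chi_1'}$. The central characters are trivial on $Z_+$, hence of finite order. This proves Theorem A. Corollary B is the case $k=1$, $n=\lfloor N/2\rfloor$. ∎
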